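\documentclass[11pt,reqno]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[parfill]{parskip}

\def\paragraph{\subsubsection*}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[definition]{Example}

\newcommand{\Can}{2^{\omega}}
\newcommand{\Nat}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathsf{R}}
\newcommand{\Fin}{\mathbb{M}}
\newcommand{\Kp}{\mathcal{K}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\rst}{{\upharpoonright}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\ran}{\operatorname{ran}}
\renewcommand{\emptyset}{\varnothing}
\renewcommand{\phi}{\varphi}

\title{Maharam's Disintegration Problem and t-Measurability}
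\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Maharam asked in 1950 whether a disintegration into $\sigma$-finite
measures must be uniformly $\sigma$-finite; Backs, Jackson and Mauldin
gave a counterexample under the Continuum Hypothesis. This paper shows
that a positive answer is consistent as well, so that the problem is
independent of ZFC. The proof rests on t-measurability, a notion from
the theory of stochastic effectivity functions, which turns out to
characterize uniform $\sigma$-finiteness.
\end{abstract}

\maketitle

\section{Introduction}

A disintegration cuts a measure $\mu$ on a Polish space $X$ into
measures $\mu_y$ which live on the fibers of a Borel map
$\phi:X\to Y$. The pieces are held together by the requirement that
$y\mapsto\mu_y(B)$ is Borel for each Borel set $B$. If all pieces are
$\sigma$-finite, then every fiber is a countable union of sets of finite
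measure, and one would like to choose these sets for all fibers at once.
The disintegration is called \emph{uniformly $\sigma$-finite} if a single
sequence of Borel subsets of $X$ does this. Maharam~\cite{Maharam} asked
whether this is always the case. (The question is unrelated to her
problem on submeasures.) For $\sigma$-finite $\mu$ it is easy to succeed
after discarding a null set of fibers, so the difficulty lies in
treating every fiber. Positive answers are known under special
assumptions on the disintegration; see Backs, Jackson and
Mauldin~\cite{BJM} for the history. These authors reformulated the
question as a uniformization problem and proved that the answer is
negative under the Continuum Hypothesis CH, with an example built from a
coanalytic set if $V=L$. To our knowledge it has remained open whether a
counterexample exists in ZFC.

A similar question of uniformity comes up in the semantics of stochastic
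nondeterminism. Doberkat and S\'anchez Terraf~\cite{DST} compare two ways
in which a set $\kappa(s)$ may depend measurably on a state $s$.
\emph{Hit-measurability} tests $\kappa(s)$ against one measurable set at
a time. \emph{T-measurability} tests it against all cuts $H_q$ of a
measurable set in a product, and asks for joint measurability in $s$ and
$q$. They show that the second notion is a parametrized form of the
first, and that the parameter is far from harmless: on Polish spaces it
makes every $\kappa(s)$ countable. T-measurability is also the property
which allows effectivity functions, i.e., maps from states to upper
closed families of sets, to be composed sequentially.

We apply this idea to Maharam's problem twice. First, the measurability
required of a disintegration is of the hit type. We prove in ZFC that its
parametrized form is \emph{equivalent} to uniform $\sigma$-finiteness
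(Theorem~\ref{t:char}). Since distinct fibers are disjoint, one may always
substitute a Borel function of $y$ for the parameter. What is needed,
then, is a model in which measurability along all Borel functions yields
joint measurability. Second, the Borel sets into which a generic point is
forced form an upper closed family, so a forcing notion which depends on
a parameter is an effectivity function. We construct a forcing for which
this function is t-measurable, and show that the property survives
countable iterations. This gives the model. In it every disintegration
into $\sigma$-finite measures is uniformly $\sigma$-finite, hence
\emph{Maharam's problem is independent of ZFC} (Theorem~\ref{t:main}). No
large cardinals are used. On the negative side, we weaken the hypothesis
CH of~\cite{BJM} to $\operatorname{cof}(\mathcal M)=\aleph_1$.

Several other ideas enter. The principle which holds in our model is a
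Borel relative of the sup-measurability statements proved consistent by
Ciesielski and Shelah~\cite{CS} for category and by Ros\l anowski and
Shelah~\cite{RS} for measure. Those statements disregard a meager or a
null set, which Maharam's problem does not permit. Our forcing is a
variant of Kumabe--Slaman forcing, and the compactness argument which
controls it is adapted from Shore and Slaman~\cite{SS}. Reflection is
combined with the definability of a forcing relation by Kunen and
Miller~\cite{KM}, and an iteration is chosen generically from countable
approximations in~\cite{GKSW}.

\paragraph{Outline}
Section~\ref{s:prelim} collects notation and classical theorems.
Section~\ref{s:kernels} introduces kernels and disintegrations, proves
the characterization, and reduces the problem to a principle about Borel
sets. The forcing and its iterations are studied in
Section~\ref{s:forcing}, and the model is built in
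Section~\ref{s:model}. Section~\ref{s:concl} lists some remaining
questions.

\section{Borel Sets and What Comes With Them}\label{s:prelim}

Our references are \cite{Kechris} for descriptive set theory and
\cite{Jech} for forcing.

\subsection{Notation}
For $E\subseteq S\times T$ we write
$E^s:=\{t\mid (s,t)\in E\}$ for the vertical cuts and
$E_t:=\{s\mid (s,t)\in E\}$ for the horizontal ones. If $f:S\to T$, put
\[
E[f]:=\{s\in S\mid (s,f(s))\in E\}.
\]
A Borel partial map always has a Borel domain. For a Polish space $X$,
let $\Kp(X)$ be the Polish space of its compact subsets and $\Fin(X)$ the
standard Borel space of its finite Borel measures. We abbreviate
$\lambda(\,\cdot\cap B)$ as $\lambda|B$. The greatest lower bound of two
finite measures is given by
\[
(\lambda\wedge\lambda')(B)=\inf_E\,\bigl(\lambda(B\cap E)+\lambda'(B\setminus E)\bigr),
\]
where $E$ may be restricted to a countable generating algebra. Hence
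$\wedge$ is a Borel operation, and $\le$ is a Borel relation on
$\Fin(X)$.

\subsection{The Toolbox}

\paragraph{Separation.}
The following facts are due to Lusin, Novikov and Souslin
\cite[14.7, 28.5, 14.12]{Kechris}.

\begin{theorem}\label{t:sep}
In standard Borel spaces the following hold.
\begin{enumerate}
\item If an analytic set is covered by countably many coanalytic sets
  $C_n$ (possibly just one), then it is covered by Borel sets
  $B_n\subseteq C_n$.
\item A map with an analytic graph is Borel.
\end{enumerate}
\end{theorem}

\paragraph{Uniformization.}
We need three selection theorems \cite[18.10, 28.8, 16.1, 18.6]{Kechris};
the first is the Lusin--Novikov Theorem.

\begin{theorem}\label{t:unif}
Let $S$ be standard Borel, $X$ Polish and $E\subseteq S\times X$ Borel.
\begin{enumerate}
\item If all $E^s$ are countable, then $E$ is the union of the graphs of
  countably many Borel partial maps.
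\item If all $E^s$ are compact, then $\{s\mid E^s\neq\emptyset\}$ is
  Borel, and there is a Borel map $g$ on this set with $g(s)\in E^s$.
\item The set $\{s\mid E^s\text{ is not meager}\}$ is Borel, and there is
  a Borel map $g$ on this set with $g(s)\in E^s$.
\end{enumerate}
\end{theorem}

\paragraph{Measures With a Parameter.}
For the next statement see \cite[17.25]{Kechris} and
\cite[Theorem 1.28]{Kallenberg}.

\begin{theorem}\label{t:meas}
Let $X$ be Polish and $W$ standard Borel.
\begin{enumerate}
\item If $g:X\times W\to[0,\infty]$ is Borel, then
  $(\lambda,w)\mapsto\int g(x,w)\,\lambda(dx)$ is Borel on
  $\Fin(X)\times W$.
\item If $w\mapsto\lambda_w$ and $w\mapsto\nu_w$ are Borel maps into
  $\Fin(X)$ with $\lambda_w\ll\nu_w$ for all $w$, then there is a Borel
  function $\theta\ge0$ on $W\times X$ such that $\theta(w,\cdot)$ is a
  density of $\lambda_w$ with respect to $\nu_w$ for all $w$.
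\end{enumerate}
\end{theorem}

\paragraph{Conventions on Forcing.}
Stronger conditions are smaller. Borel sets and maps are reinterpreted in
generic extensions through their codes. All $\boldsymbol\Pi^1_1$
statements about them persist, in particular inclusions between Borel
sets. Having countable cuts persists by Theorem~\ref{t:unif}(1). We use
the product lemma and two standard facts on finite support iterations:
they preserve the countable chain condition (ccc), and the quotient by an
initial segment is equivalent to the finite support iteration of the
remaining iterands.

\section{The Protagonists: Kernels and Disintegrations}\label{s:kernels}

In this section $X$ and $Y$ are nonempty Polish spaces.

\subsection{Kernels}

\begin{definition}
A \emph{kernel} from $Y$ to $X$ is a family $(\mu_y)_{y\in Y}$ of Borel
measures on $X$ such that $y\mapsto\mu_y(B)$ is Borel for each Borel set
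$B$. It is
\begin{enumerate}
\item \emph{pointwise $\sigma$-finite} iff each $\mu_y$ is
  $\sigma$-finite;
\item \emph{uniformly $\sigma$-finite} iff there are Borel sets $B_n$
  with $\mu_y(B_n)<\infty$ and $\mu_y(X\setminus\bigcup_n B_n)=0$ for all
  $n$ and all $y$;
\item \emph{fibered} by the Borel map $\phi:X\to Y$ iff
  $\mu_y(X\setminus\phi^{-1}[\{y\}])=0$ for all $y$.
\end{enumerate}
A \emph{disintegration} of a measure $\mu$ on $X$, with respect to $\phi$
and a measure $\nu$ on $Y$, is a kernel fibered by $\phi$ with
$\mu(B)=\int\mu_y(B)\,\nu(dy)$ for all Borel sets $B$.
\end{definition}

Maharam's problem, as formulated in \cite{BJM}, asks whether every
pointwise $\sigma$-finite disintegration of a $\sigma$-finite measure is
uniformly $\sigma$-finite. A fibered kernel disintegrates $\mu_{y_0}$
with respect to the point mass at $y_0$. So a positive answer is
equivalent to
\begin{itemize}
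\item[(M)] \emph{Every pointwise $\sigma$-finite fibered kernel between
  Polish spaces is uniformly $\sigma$-finite.}
\end{itemize}

We now transfer the parametrized measurability of \cite{DST} from sets to
measures.

\begin{definition}
A kernel is \emph{t-measurable} iff $(y,w)\mapsto\mu_y(H_w)$ is Borel on
$Y\times W$ whenever $W$ is standard Borel and $H\subseteq X\times W$ is
Borel.
\end{definition}

For kernels which are not fibered, this is provably an additional
requirement. The example is in the spirit of the non-constructive random
countable sets of Kendall~\cite{Kendall}.

\begin{example}\label{e:zfc}
Let $X=\Can$ and $Y=X^{\Nat}$. The counting measures $\kappa_y$ of the
sets $\ran y$ form a kernel. Take distinct points $x_\xi\in X$ for
$\xi<\omega_1$, and for $\xi>0$ let $y_\xi\in Y$ enumerate
$\{x_\eta\mid\eta<\xi\}$. The uncountable set of all $y_\xi$ has a subset
$E$ which is not Borel. Put $\mu_y:=\kappa_y+\delta_{x_\xi}$ if
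$y=y_\xi\in E$, and $\mu_y:=\kappa_y$ otherwise.

If $\mu_y(B)\neq\kappa_y(B)$, then $y=y_\xi$, where $x_\xi\in B$ and only
finitely many $\eta<\xi$ have $x_\eta\in B$. For a given $B$ there are
only countably many such $\xi$. Thus $(\mu_y)$ is a pointwise
$\sigma$-finite kernel. It is not t-measurable, since
$E=\{y\mid\mu_y(H_y)>0\}$ for $H:=\{(x,w)\mid x\notin\ran w\}$.
\end{example}

\subsection{Densities for t-Measurable Kernels}
We will show that a t-measurable, pointwise $\sigma$-finite kernel has a
Borel density with respect to a finite kernel. Finding the finite kernel
requires a selection argument, which comes first. Write
$d(\lambda,\lambda'):=\sup_B|\lambda(B)-\lambda'(B)|$. The lemma is an
instance of the covering theorem of Burgess and Hillard
\cite[Section 35]{Kechris}. We give a direct proof, patterned after
Shinko's proof of the Lusin--Novikov Theorem~\cite{Shinko}.

\begin{lemma}\label{l:cover}
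Let $\mathcal A\subseteq Y\times\Fin(X)$ be analytic, and assume that
each $\mathcal A^y$ is a $d$-separable set of probability measures. Then
there are Borel maps $y\mapsto\nu^n_y$ ($n\in\Nat$) into the
subprobabilities on $X$ such that each $(y,\lambda)\in\mathcal A$
satisfies $d(\lambda,\nu^n_y)\le1/2$ for some $n$.
\end{lemma}

\begin{proof}
0. Let $M$ be the compact metrizable space of probability measures on a
metrizable compactification of $X$, with a countable base $(O_n)$. We
regard $\mathcal A$ as a subset of $Y\times M$. It suffices to find maps
into $M$, since their values may be restricted to $X$ afterwards. On $M$
the distance $d$ is the supremum of $|\int g\,d\lambda-\int g\,d\lambda'|$
over continuous $g$ with values in $[0,1]$. Hence
$\Gamma:=\{(\lambda,\lambda')\mid d(\lambda,\lambda')>1/2\}$ is open.
Call a subset of $Y\times M$ \emph{narrow} if it is analytic and its
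vertical cuts have $d$-diameter at most $1/2$. Call it \emph{small} if
countably many narrow sets cover it.

1. One Borel map suffices for a narrow set $E$. Indeed,
\[
E':=\{(y,\lambda')\mid(\lambda,\lambda')\in\Gamma\text{ for some }\lambda\in E^y\}
\]
is analytic, has open vertical cuts and is disjoint from $E$. So it is
covered by the sets $C_n\times O_n$, where
$C_n:=\{y\mid E^y\cap O_n=\emptyset\}$ is coanalytic. By
Theorem~\ref{t:sep}(1) it is covered by Borel sets
$D_n\subseteq C_n\times O_n$, and by the same theorem the projection of
$D_n$ lies in a Borel set $B_n\subseteq C_n$. The complement of
$\bigcup_nB_n\times O_n$ is Borel, has compact cuts, contains $E$ and
misses $E'$. A Borel selection from it (Theorem~\ref{t:unif}(2)),
extended by a constant, is as required.

2. It remains to prove that $\mathcal A$ is small. Assume it is not, and
let $(\pi,m):\Nat^\Nat\to\mathcal A$ be continuous and onto. A subset of
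$\Nat^\Nat$ is called small if its image is. Call a finite family
$U_0,\dots,U_k$ of Borel subsets of $\Nat^\Nat$ \emph{thick} if there is
no Borel cover $B_0,\dots,B_k$ of $Y$ with all $U_i\cap\pi^{-1}[B_i]$
small. The family consisting of $\Nat^\Nat$ alone is thick. A thick
family has the following properties.
\begin{itemize}
\item[(a)] The closures of the sets $\pi[U_i]$ have a common point.
\item[(b)] If $U_0=\bigcup_nU_0^n$ with Borel sets $U_0^n$, then the
  family stays thick when $U_0$ is replaced by a suitable $U_0^n$.
\item[(c)] There are basic open sets with $O\times O'\subseteq\Gamma$
  such that the family stays thick when $U_0$ is replaced by the two sets
  $U_0\cap m^{-1}[O]$ and $U_0\cap m^{-1}[O']$.
\end{itemize}
If (a) fails, the complements of the closures contradict thickness. If
(b) fails, as witnessed by covers $(B_i^n)_{i\le k}$, use
$B_0:=\bigcap_nB_0^n$ and $B_i:=\bigcup_nB_i^n$ for $i>0$.

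Suppose that (c) fails, as witnessed by a cover
$D^j,D'^j,B_1^j,\dots,B_k^j$ for each pair $j=(O,O')$. Put
$B_i:=\bigcup_jB_i^j$ for $i>0$ and $B_0:=Y\setminus\bigcup_{i>0}B_i$.
Remove from $U_0\cap\pi^{-1}[B_0]$ all the small sets
\[
U_0\cap m^{-1}[O]\cap\pi^{-1}[D^j]\quad\text{and}\quad
U_0\cap m^{-1}[O']\cap\pi^{-1}[D'^j].
\]
Since $B_0\subseteq D^j\cup D'^j$ for all $j$, no two remaining points
$u,u'$ satisfy $\pi(u)=\pi(u')$ and $(m(u),m(u'))\in\Gamma$. So the
remainder has a narrow image, and $B_0,\dots,B_k$ contradicts thickness.

3. Applying (c) and (b) to one member of the family after the other, we
obtain basic clopen sets $U_s$ for $s\in2^{<\omega}$ with vanishing
diameters such that $U_{s0}\cup U_{s1}\subseteq U_s$,
$m[U_{s0}]\times m[U_{s1}]\subseteq\Gamma$, and each level
$(U_s)_{|s|=n}$ is thick. For $c\in\Can$ let $u_c$ be the point in
$\bigcap_nU_{c\rst n}$. By (a) and continuity, all $\pi(u_c)$ are equal
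to one point $y$. The measures $m(u_c)\in\mathcal A^y$ have pairwise
distances greater than $1/2$, which contradicts separability.
\end{proof}

This leads to the characterization announced in the introduction. Joint
measurability on compact sets, its second condition, is also discussed in
\cite{BJM}.

\begin{theorem}\label{t:char}
For a pointwise $\sigma$-finite kernel $(\mu_y)$ from $Y$ to $X$ the
following are equivalent.
\begin{enumerate}
\item The kernel is t-measurable.
\item The map $(y,K)\mapsto\mu_y(K)$ is Borel on $Y\times\Kp(X)$.
\item There are a kernel $(\nu_y)$ of subprobabilities and a Borel
  function $\theta:Y\times X\to[0,\infty)$ with
  $\mu_y(B)=\int_B\theta(y,x)\,\nu_y(dx)$ for all $y$ and $B$.
\end{enumerate}
A fibered kernel satisfies these conditions iff it is uniformly
$\sigma$-finite.
\end{theorem}

\begin{proof}
1. Condition (3) implies (1) by Theorem~\ref{t:meas}(1). Condition (1)
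implies (2), because $\{(x,K)\mid x\in K\}$ is closed. Assume (2). For
closed $F$ the map $K\mapsto K\cap F$ is Borel. By the
$\pi$-$\lambda$-Theorem, $(y,K)\mapsto\mu_y|K$ is therefore a Borel map
from the Borel set $\{(y,K)\mid\mu_y(K)<\infty\}$ into $\Fin(X)$. Hence
\[
\mathcal A:=\bigl\{\bigl(y,\ \mu_y(K)^{-1}\cdot\mu_y|K\bigr)\bigm|
K\in\Kp(X),\ 0<\mu_y(K)<\infty\bigr\}
\]
is analytic. Its cuts are $d$-separable, since $L^1(\mu_y)$ is separable.
Take $\nu^n_y$ from Lemma~\ref{l:cover}, and put
$\nu_y:=\sum_n2^{-n-1}\nu^n_y$. If $\mu_y(B)>0$, then $B$ contains a
compact set $K$ of finite positive measure, and $\nu^n_y(K)\ge1/2$ for
some $n$. Thus $\mu_y\ll\nu_y$ for every $y$.

2. Let $\theta_y$ be a finite density of $\mu_y$ with respect to $\nu_y$.
For $k\in\Nat$ let $\lambda^k_y$ be the measure with density
$\min(\theta_y,k)$. We claim that $\lambda\in\Fin(X)$ equals
$\lambda^k_y$ iff $\lambda\le k\nu_y$ and there is a sequence of compact
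sets $K_n$ with
\[
\mu_y(K_n)<\infty,\qquad\nu_y(X\setminus K_n)\to0,\qquad
\lambda|K_n=(\mu_y|K_n)\wedge k\nu_y .
\]
Sequences with the first two properties exist, by $\sigma$-finiteness of
$\mu_y$ and inner regularity of $\nu_y$. The third property says that
$\lambda|K_n=\lambda^k_y|K_n$, and a measure below $k\nu_y$ is
concentrated on $\bigcup_nK_n$. This proves the claim. It shows that
$y\mapsto\lambda^k_y$ has an analytic graph, so this map is Borel by
Theorem~\ref{t:sep}(2).

Theorem~\ref{t:meas}(2) provides jointly Borel densities $\theta^k$ for
these kernels. For each $y$ we have $\sup_k\theta^k(y,\cdot)=\theta_y$
almost everywhere with respect to $\nu_y$. Let $\theta$ be
$\sup_k\theta^k$ where this is finite, and $0$ elsewhere. Then (3) holds.

3. If the kernel is fibered by $\phi$ and satisfies (3), then the Borel
sets $B_n:=\{x\mid\theta(\phi(x),x)\le n\}$ cover $X$, and
$\mu_y(B_n)\le n$. Conversely, witnesses $B_n$ for uniform
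$\sigma$-finiteness may be taken disjoint. Then $\mu_y=\sum_n\mu_y|B_n$,
and (1) follows from Theorem~\ref{t:meas}(1).
\end{proof}

\subsection{Superposition}
Disjoint fibers let us choose the parameter separately for each $y$,
provided we do so in a Borel way. This suggests the following principle.
\begin{itemize}
\item[(S)] \emph{Let $Y$ and $W$ be standard Borel and
  $A\subseteq Y\times W$. If $A[f]$ is Borel for every Borel map
  $f:Y\to W$, then $A\setminus(D\times W)$ is Borel for some countable
  $D\subseteq Y$.}
\end{itemize}
The exceptional set cannot be avoided, since every subset of
$D\times W$ satisfies the hypothesis.

\begin{proposition}\label{p:SM}
{\rm(S)} implies {\rm(M)}.
\end{proposition}

\begin{proof}
Let $(\mu_y)$ be pointwise $\sigma$-finite and fibered by $\phi$. Fix a
Borel set $H\subseteq X\times W$ and a real $c$, and put
$A:=\{(y,w)\mid\mu_y(H_w)>c\}$. For Borel $f:Y\to W$ we have
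\[
\mu_y(H_{f(y)})=\mu_y\bigl(H[f\circ\phi]\bigr),
\]
and $H[f\circ\phi]$ is a Borel set which does not depend on $y$. So
$A[f]$ is Borel. Each cut $A^y$ is Borel by Theorem~\ref{t:meas}(1),
because $\mu_y$ is a countable sum of finite measures. Now (S) shows that
$A$ is Borel. The kernel is thus t-measurable, and Theorem~\ref{t:char}
applies.
\end{proof}

Before constructing a model of (S), we record that the failure of CH is
not enough. Recall that $\operatorname{cof}(\mathcal M)$ is the least
size of a cofinal family of meager sets. It equals $\aleph_1$ under CH,
and also in the Sacks model, where $2^{\aleph_0}=\aleph_2$~\cite{BJ}. The
case of CH in the next statement is due to \cite{BJM}.

\begin{proposition}\label{p:neg}
If $\operatorname{cof}(\mathcal M)=\aleph_1$, then {\rm(M)} fails.
\end{proposition}

\begin{proof}
1. Let $Y=\Can$ and $X=\Can\times\Can$, and let $\phi$ be the first
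projection. Choose an increasing cofinal sequence
$(M_\xi)_{\xi<\omega_1}$ of meager Borel subsets of $X$, each closed under
finite changes of the second coordinate. The Borel sets
$C_\xi:=\{y\mid M_\xi^y\text{ is not meager}\}$ increase. They are meager
by the Kuratowski--Ulam Theorem, and they cover $Y$ because vertical
lines are meager. On $C_\xi\setminus\bigcup_{\eta<\xi}C_\eta$ choose by
Theorem~\ref{t:unif}(3) a Borel map whose graph avoids
$\bigcup_{\eta<\xi}M_\eta$. Let $g:Y\to\Can$ be the union of these maps,
and let $\mu_y$ be the counting measure of
\[
\{(y,z)\mid z\text{ differs from }g(y)\text{ in finitely many places}\}.
\]
Then $g$ is Borel on each $C_\eta$, and $\mu_y(M_\eta)=0$ for
$y\notin C_\eta$.

2. Given a Borel set $B$, choose an open set $U$ and $\eta$ with
$B\triangle U\subseteq M_\eta$. The map $y\mapsto\mu_y(B)$ is Borel on
$C_\eta$. Outside $C_\eta$ it equals $\infty$ on the open set $\phi[U]$,
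and $0$ elsewhere. Thus we have a pointwise $\sigma$-finite fibered
kernel. If $\mu_y(B)<\infty$ for all $y$, then $\phi[U]\subseteq C_\eta$,
so $U$ is empty and $B$ is meager. Countably many such sets lie in one
$M_\eta$, and hence do not carry $\mu_y$ for $y\notin C_\eta$.
\end{proof}

\section{Forcing a Parameter}\label{s:forcing}

To obtain (S), we will add Borel functions which can be steered through
prescribed points of the plane, while keeping the forcing relation Borel.

\subsection{The Conditions}
Consider the alphabet $\{0,1,\sharp,\square\}$, in which $\sharp$ means
``start again'' and $\square$ is a blank. If a finite or infinite word has
a last $\sharp$, its \emph{output} is the sequence of binary digits after
that $\sharp$. Let $\Omega$ be the compact space of all maps from
$2^{<\omega}$ to the alphabet. A \emph{labelling of height $m$} is such a
map defined on $2^{<m}$. The \emph{word of $r$ along $y\in\Can$} is
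$(r(y\rst k))_k$, both for $r\in\Omega$ and for labellings.

Put $Z:=\Can\cup\{\bot\}$. For $r\in\Omega$ let $r\langle y\rangle\in Z$
be the output of the word of $r$ along $y$ if this exists and is
infinite, and $\bot$ otherwise. This is a Borel function of $(r,y)$. An
\emph{assignment} is a partial function from $\Can$ to $Z$.

\begin{definition}
A \emph{condition} is a triple $p=(s,u,N)$, where $s$ is a labelling of
some height $m$, $u$ is a finite partial function from $\Can$ to $\Can$,
and $N\subseteq\Can$ is finite, such that
\begin{itemize}
\item[(C1)] for $y\in\dom u$, the word of $s$ along $y$ contains
  $\sharp$, and its output is an initial segment of $u(y)$;
\item[(C2)] $x\rst m\neq y\rst m$ for $x\in N$ and $y\in\dom u$.
\end{itemize}
The points of $\dom u$ are \emph{active}, those of $N$ are \emph{frozen}.
A condition $(s',u',N')$ of height $m'$ extends $p$ iff $s'\supseteq s$,
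$u'\supseteq u$, $N'\supseteq N$, and
\begin{equation}\label{e:order}
s'(x\rst k)=\square\quad\text{and}\quad s'(y\rst k)\neq\sharp
\qquad(x\in N,\ y\in\dom u,\ m\le k<m').
\end{equation}
For an assignment $h$, the forcing $\QQ(h)$ consists of the conditions
with $u\subseteq h$.
\end{definition}

Let $[p]$ be the set of all $r\in\Omega$ which extend $s$, satisfy
\eqref{e:order} in place of $s'$ for all $k\ge m$, and have
$r\langle y\rangle=u(y)$ for all active $y$. The conditions form a
standard Borel space, and ``$r\in[p]$'' is a Borel relation.

Three observations will be used repeatedly. Prolonging $s$ by blanks
always gives an extension. Conditions with the same $s$ and the same $u$
are compatible. Finally, if $(s,u,N)$ and $(s',u',N')$ have a common
extension, they have one of the form $(s'',u\cup u',N\cup N')$; so
compatibility is a Borel relation which does not depend on $h$.

\begin{lemma}\label{l:basic}
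Let $h$ be an assignment.
\begin{enumerate}
\item $\QQ(h)$ is ccc.
\item If $h(y)\in\Can$ and $y$ is neither active nor frozen in
  $p\in\QQ(h)$, then $y$ is active in some extension of $p$ in $\QQ(h)$.
\item If $G$ is generic for $\QQ(h)$, then the union $r$ of its
  labellings belongs to $\Omega$, and $G=\{p\in\QQ(h)\mid r\in[p]\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. By the $\Delta$-system lemma, among uncountably many conditions there
are two, $(s,u,N)$ and $(s,u',N')$, with the same labelling such that no
point is active in one and frozen in the other. Prolong $s$ by blanks
until (C2) holds for $u\cup u'$ and $N\cup N'$.

2. Prolong the labelling by blanks to a height $m$ at which $y\rst m$
differs from $x\rst m$ for all active and frozen points $x$. Then write
$\sharp$ at $y\rst m$ and blanks on the rest of that level, and add
$(y,h(y))$ to $u$.

3. In the same way one can append the next digit of $u(y)$ along an
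active point $y$. By genericity, $r\in\Omega$ and $r\in[p]$ for all
$p\in G$. Conversely, let $r\in[p]$ and $p'\in G$. No point is active in
one of these conditions and frozen in the other, because the word of $r$
has infinitely many digits along an active point and only finitely many
along a frozen one. So $(r\rst2^{<m},u\cup u',N\cup N')$ extends both for
large $m$. Being compatible with all members of $G$, the condition $p$
belongs to $G$.
\end{proof}

Adding pairs $(y,\bot)$ to an assignment does not change its forcing.
Their purpose is to prevent larger assignments from activating $y$, and
the next lemma shows what is gained by this.

\begin{lemma}\label{l:transfer}
Let $g\subseteq h$ be assignments, and let $\mathcal D$ be predense in
$\QQ(g)$. If all frozen points of members of $\mathcal D$ lie in
$\dom g$, then $\mathcal D$ is predense in $\QQ(h)$.
\end{lemma}

\begin{proof}
Let $q=(s,u,N)\in\QQ(h)$. We may assume that its active and frozen points
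have pairwise distinct restrictions to the height of $s$. Put
$L:=\dom u\setminus\dom g$ and $u_0:=u\rst\dom g$. Then
$(s,u_0,N\cup L)\in\QQ(g)$. So this condition and some
$q_1=(s_1,u_1,N_1)\in\mathcal D$ have a common extension
$(s',u_0\cup u_1,N\cup L\cup N_1)$.

Along the points of $L$, the labelling $s'$ adds only blanks to $s$, so
(C1) holds for $s'$ and $u\cup u_1$. Moreover $L$ is disjoint from
$N\cup N_1$, as $N_1\subseteq\dom g$. Prolong $s'$ by blanks to a
labelling $s''$ whose height separates $L$ from $N\cup N_1$. Then
$(s'',u\cup u_1,N\cup N_1)\in\QQ(h)$ extends $q$ and $q_1$.
\end{proof}

\subsection{The Forcing Relation Is t-Measurable}
We now let countable assignments depend on a parameter from a standard
Borel space $S$.

\begin{definition}
A \emph{plan} over $S$ is a Borel set $e\subseteq S\times\Can\times Z$
such that each cut $e^v$, $v\in S$, is a countable assignment. A
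\emph{padding} of $e$ is a plan $\bar e\supseteq e$ with
$\bar e\setminus e\subseteq S\times\Can\times\{\bot\}$.
\end{definition}

The set $\{(v,y)\mid y\in\dom e^v\}$ is Borel by
Theorem~\ref{t:unif}(1). A padding satisfies $\QQ(\bar e^v)=\QQ(e^v)$,
and a countable union of paddings of $e$ is again a padding of $e$.

\begin{proposition}\label{p:step}
Let $e$ be a plan over $S$ and $\Phi\subseteq S\times\Omega$ Borel. There
are a Borel set $T\subseteq S$ and a padding $\bar e$ of $e$ such that in
every generic extension, for all $v\in S$ and all assignments
$h\supseteq\bar e^v$,
\[
v\in T\iff\QQ(h)\Vdash(v,\dot r)\in\Phi .
\]
\end{proposition}

\begin{proof}
1. A \emph{list} is a countable family of Borel partial maps $p_j$ on $S$
with $p_j(v)\in\QQ(e^v)$. We claim that each list $(p_j)$ has a
\emph{complementary} list $(q_i)$. By this we mean that for every $v$,
each $q_i(v)$ is incompatible with each $p_j(v)$, and all these
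conditions together are predense in $\QQ(e^v)$.

By Theorem~\ref{t:unif}(1), the pairs $(s,u)$ with
$(s,u,\emptyset)\in\QQ(e^v)$ are enumerated by countably many Borel
partial maps $v\mapsto(s_l(v),u_l(v))$. For each $l$ and each $k\ge0$,
let $L_{l,k}$ be the set of all $(v,x_1,\dots,x_k)$ for which
\[
\bigl(s_l(v),u_l(v),\{x_1,\dots,x_k\}\bigr)
\]
is a condition incompatible with every $p_j(v)$. This set is Borel. For
fixed $v$, requirement (C2) defines a clopen set of tuples. Within it,
compatibility with $p_j(v)$ is an open property: a labelling of height
$m'$ which witnesses it remains a witness when the $x_i$ are changed
beyond their first $m'$ digits. Hence $L_{l,k}^v$ is compact.

Select a tuple from each nonempty cut by Theorem~\ref{t:unif}(2), and let
$q_{l,k}(v)$ be the corresponding condition. If $q\in\QQ(e^v)$ is
incompatible with all $p_j(v)$, it comes from a tuple in some
$L^v_{l,k}$. Then $q_{l,k}(v)$ is defined and shares its first two
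components with $q$, so the two are compatible. This proves the claim.
Being complementary is a $\boldsymbol\Pi^1_1$ statement, so it persists
in generic extensions.

2. Call a Borel set $\Phi$ \emph{listed} if there are a list $(p_j)$ and
a padding $\bar e$ such that in every generic extension, for all $v$ and
all $h\supseteq\bar e^v$,
\[
\QQ(h)\Vdash\bigl((v,\dot r)\in\Phi\iff p_j(v)\in\dot G\text{ for some }j\bigr).
\]
A set $B\times\{r\mid r\supseteq s\}$ with $B$ Borel is listed, through
the constant map on $B$ with value $(s,\emptyset,\emptyset)$. Countable
unions of listed sets are listed, since we may merge the lists and the
paddings.

Let $\Phi$ be listed through $(p_j)$ and $\bar e$, and let $(q_i)$ be a
complementary list. Enlarge the padding so that $\dom\bar e^v$ contains
all frozen points of all $p_j(v)$ and $q_i(v)$. By
Lemma~\ref{l:transfer}, applied in the extension with $g=\bar e^v$, these
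conditions are predense in $\QQ(h)$ for every $h\supseteq\bar e^v$. A
generic filter therefore meets exactly one of the two lists, so $(q_i)$
lists the complement of $\Phi$. Consequently every Borel set is listed.

3. Given $\Phi$, take a list and a padding for its complement. Let $T$ be
the set of those $v$ at which no map of this list is defined.
\end{proof}

Taking $h=\bar e^v$, we see that the effectivity function
$v\mapsto\{B\mid\QQ(e^v)\Vdash\dot r\in B\}$ is t-measurable in the sense
of \cite{DST}, with $\Omega$ in place of a space of measures. The
proposition adds that the same Borel set $T$ serves for all extensions
$h$ of the padding, however complicated they are.

\subsection{Sequential Composition}
Let $a$ be a countable set of ordinals. A \emph{schedule} on $a$ over $S$
is a family $e=(e_\eta)_{\eta\in a}$, where $e_\eta$ is a plan over
$S\times\Omega^{a\cap\eta}$. Schedules are padded coordinatewise.

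By an \emph{iteration} we mean a finite support iteration $\PP$ of
forcings $\QQ(\dot h_\eta)$, where $\eta$ runs through an interval of
ordinals containing $a$. We write $\PP_\eta$ for its part below $\eta$,
and $\dot r=(\dot r_\eta)_\eta$ for the sequence of generic points. The
iteration \emph{follows $e$ at $v\in S$} iff
\[
\PP_\eta\Vdash\dot h_\eta\supseteq e_\eta^{(v,\,\dot r\rst(a\cap\eta))}
\qquad\text{for all }\eta\in a.
\]
Nothing is required of the assignments at coordinates outside $a$.

\begin{proposition}\label{p:iter}
Let $e$ be a schedule on $a$ over $S$, and let
$\Phi\subseteq S\times\Omega^a$ be Borel. There are a Borel set
$T\subseteq S$ and a padding $\bar e$ of $e$ such that in every generic
extension, for all $v\in S$ and all iterations $\PP$ which follow
$\bar e$ at $v$,
\[
v\in T\iff\PP\Vdash(v,\dot r\rst a)\in\Phi .
\]
\end{proposition}

\begin{proof}
0. We use induction on the order type of $a$, for all $S$ at once. The
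conclusion survives an enlargement of the padding, so we may always merge
countably many paddings. If $a$ is empty, take $T=\Phi$.

1. Let $\eta$ be the largest element of $a$. Proposition~\ref{p:step},
applied to $e_\eta$ and $\Phi$, gives a padding of $e_\eta$ and a Borel
set $T'\subseteq S\times\Omega^{a\cap\eta}$. If the iteration follows the
padded schedule, that proposition applies in the extension by
$\PP_\eta$. Hence $\PP$ forces $(v,\dot r\rst a)\in\Phi$ iff it forces
$(v,\dot r\rst(a\cap\eta))\in T'$. Now apply the induction hypothesis to
$a\cap\eta$ and $T'$.

2. Assume that $a$ is nonempty and has no largest element. Choose
$\gamma_0<\gamma_1<\cdots$ cofinal in $a$, with $\gamma_0=\min a$. Put
$a_n:=a\cap\gamma_n$ and $S_n:=S\times\Omega^{a_n}$. Call $\Phi$
\emph{good} if there are a padding $\bar e$ and Borel sets
$T_n\subseteq S_n$ with this property: in every generic extension, if
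$\PP$ follows $\bar e$ at $v$, then each $\PP_{\gamma_n}$ forces
\begin{equation}\label{e:good}
(v,\dot r\rst a_n)\in T_n\iff
\text{the quotient }\PP/\PP_{\gamma_n}\text{ forces }(v,\dot r\rst a)\in\Phi .
\end{equation}
We show that all Borel sets are good. This suffices, because $S_0=S$ and
$T:=T_0$ is then as required.

Suppose first that $\Phi$ depends only on $S_m$. For $n\ge m$, let $T_n$
be $\Phi$ itself. For $n<m$, regard $(e_\eta)_{\eta\in a_m\setminus a_n}$
as a schedule over $S_n$, and take $T_n$ and the padding from the
induction hypothesis. This gives \eqref{e:good}, since the quotient is an
iteration which follows this padded schedule at $(v,r\rst a_n)$. Such
sets generate the Borel sets of $S\times\Omega^a$. Countable
intersections of good sets are good, as one sees by intersecting the sets
$T_n$.

3. Let $\Phi$ be good, with witnesses $T_m$, and work in an extension by
$\PP_{\gamma_n}$. We claim that the quotient forces
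$(v,\dot r\rst a)\notin\Phi$ iff it forces
\begin{equation}\label{e:compl}
(v,\dot r\rst a_m)\notin T_m\quad\text{for all }m\ge n .
\end{equation}
One direction holds because $(v,r\rst a_m)\in T_m$ implies
$(v,r\rst a)\in\Phi$, by \eqref{e:good}. For the other, let a condition
force $(v,\dot r\rst a)\in\Phi$. Its restriction to $\sup a$ forces the
same, since this Borel statement involves no later coordinates. The
restriction has finite support, which lies below some $\gamma_m$ with
$m\ge n$. By \eqref{e:good} it forces $(v,\dot r\rst a_m)\in T_m$.

For each $n$, the set described by \eqref{e:compl} is good by step~2. Its
$n$-th witness serves as the $n$-th witness for the complement of $\Phi$.
So the good sets are closed under complements as well.
\end{proof}

\section{Maharam's Problem: A Generic Model}\label{s:model}

The ground model $V$ is assumed to satisfy CH. We first choose the plans
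generically, and then run the iteration which follows them.

\subsection{The Construction}
Let $\eta\le\omega_2$. A set, map or plan over $\Omega^\eta$ is called
\emph{coded} if it is obtained from a Borel set, map or plan of $V$ over
$\Omega^b$, for some countable $b\subseteq\eta$, by ignoring the other
coordinates. We call $b$ a \emph{support} for it. For $\eta<\omega_2$ and
a fixed target space, there are at most $\aleph_1$ coded objects.

For $\eta<\omega_2$, let $\RR_\eta$ be the set of coded plans over
$\Omega^\eta$, ordered by reverse inclusion. Let $\RR$ be the product of
these posets with countable supports. The union of an increasing sequence
of plans is a plan, so $\RR$ is countably closed. By CH and the
$\Delta$-system lemma, it has the $\aleph_2$-chain condition.

Let $\bH$ be generic for $\RR$. In $V[\bH]$ define the finite support
iteration $\PP$ of the forcings $\QQ(\dot h_\eta)$, $\eta<\omega_2$, by
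\begin{equation}\label{e:h}
h_\eta:=\bigcup\{\rho(\eta)^{r\rst\eta}\mid\rho\in\bH\}.
\end{equation}
This is an assignment, since $\bH$ is directed. Let $\bG$ be generic for
$\PP$, with the sequence $r=(r_\eta)_{\eta<\omega_2}$ of generic points.
Our model is $V[\bH][\bG]$. It has the same cardinals and cofinalities as
$V$, because $\PP$ is ccc.

\begin{lemma}\label{l:read}
In $V[\bH]$, let $\gamma\le\omega_2$. Every statement of the forcing
language of $\PP_\gamma$ is forced to be equivalent to
$\dot r\rst\gamma\in C$ for some coded set $C$. Every $\PP_\gamma$-name
for a point of a standard Borel space from $V$ is forced to equal
$F(\dot r\rst\gamma)$ for some coded map $F$.
\end{lemma}

\begin{proof}
We use induction on $\gamma$. Since $\RR$ adds no countable sequences of
elements of $V$, all Borel codes and countable supports lie in $V$. The
second assertion follows from the first by embedding the space into
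$\Can$ and treating each digit separately. By the ccc, the first one
needs to be checked only for the statements $p\in\dot\bG$. By
Lemma~\ref{l:basic}(3), such a statement says that $r_\eta\in[p(\eta)]$
for the finitely many $\eta$ in the support of $p$. The induction
hypothesis applies to the $\PP_\eta$-names $p(\eta)$.
\end{proof}

\paragraph{Intermediate Models.}
In view of the lemma, we take the entries of conditions in $\PP$ to be
coded maps. Fix $\alpha<\omega_2$. Then $\PP_\alpha$ is the same whether
it is computed in $V[\bH]$ or in $V[\bH\rst\alpha]$. This follows by
induction: for $\eta<\alpha$, the extensions of these two models by
$\PP_\eta$ have the same reals and the same $h_\eta$, hence the same
$\QQ(h_\eta)$. Put
\[
\VV_\alpha:=V[\bH\rst\alpha][\bG\cap\PP_\alpha].
\]
Let $\RR^\alpha\in V$ be the part of $\RR$ on $[\alpha,\omega_2)$, and let
$\bH^\alpha$ be the corresponding part of $\bH$. By the product lemma,
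$\bH^\alpha$ is generic for $\RR^\alpha$ over $\VV_\alpha$. The final
model is a generic extension of $\VV_\alpha[\bH^\alpha]$ by the iteration
$\PP^\alpha$ on $[\alpha,\omega_2)$ which \eqref{e:h} defines from
$\bH^\alpha$ and $r\rst\alpha$.

By Lemma~\ref{l:read}, the models $\VV_\alpha$ and
$\VV_\alpha[\bH^\alpha]$ have the same reals, namely the $\aleph_1$ values
$F(r\rst\alpha)$ of coded maps. Every real of the final model lies in
some $\VV_\alpha$. If $\alpha$ has cofinality $\omega_1$, then every real
of $\VV_\alpha$ lies in some $\VV_\beta$ with $\beta<\alpha$.

\begin{lemma}\label{l:reflect}
Let $A\subseteq\Can\times\Can$ belong to $V[\bH][\bG]$. There is a closed
unbounded subset of $\omega_2$ such that $A\cap\VV_\alpha\in\VV_\alpha$
for all its members $\alpha$ of cofinality $\omega_1$.
\end{lemma}

\begin{proof}
Fix a name $\dot A$ and work in $V$. For each coded map $F$ into
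$\Can\times\Can$, Lemma~\ref{l:read} gives a maximal antichain
$\mathcal D_F\subseteq\RR$ and coded sets $C_{F,\rho}$ such that each
$\rho\in\mathcal D_F$ forces
\[
\PP\Vdash\bigl(F(\dot r)\in\dot A\iff\dot r\in C_{F,\rho}\bigr).
\]
Each $\mathcal D_F$ has size at most $\aleph_1$. So the following holds
on a closed unbounded set of $\alpha$: if $F$ has a support bounded below
$\alpha$, then all $\rho\in\mathcal D_F$ and all $C_{F,\rho}$ have
supports in $\alpha$. If moreover $\alpha$ has cofinality $\omega_1$, then
$A\cap\VV_\alpha$ consists of those values $F(r\rst\alpha)$ for which
$r\rst\alpha\in C_{F,\rho}$, where $\rho$ is the member of
$\mathcal D_F$ in $\bH\rst\alpha$. This definition can be carried out in
$\VV_\alpha$.
\end{proof}

\subsection{Recovering a Set From One Superposition}
The point $r_\alpha$ determines a Borel map $f_\alpha:\Can\to\Can$. We put
$f_\alpha(y):=r_\alpha\langle y\rangle$ if this is not $\bot$, and let
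$f_\alpha(y)$ be the zero sequence otherwise. We show now that a Borel
description of $A[f_\alpha]$ yields one of the trace of $A$ on
$\VV_\alpha$, up to countably many vertical lines.

\begin{proposition}\label{p:main}
In $V[\bH][\bG]$, let $A\subseteq\Can\times\Can$ and $\alpha<\omega_2$ be
such that $A[f_\alpha]$ is Borel and $A':=A\cap\VV_\alpha$ belongs to
$\VV_\alpha$. Then there are a Borel set $B$ with a code in $\VV_\alpha$
and a set $D$ which is countable in $\VV_\alpha$ such that
\[
(y,z)\in A\iff(y,z)\in B
\]
for all $y,z\in\Can\cap\VV_\alpha$ with $y\notin D$.
\end{proposition}

\begin{proof}
1. The set $A[f_\alpha]$ is $\boldsymbol\Sigma^0_\xi$ for some
$\xi<\omega_1$. It is thus a cut of the usual universal
$\boldsymbol\Sigma^0_\xi$ set, which has a code in $V$. Applying
Lemma~\ref{l:read} to the real at which we cut, we find a coded set
$\Phi$ with $A[f_\alpha]=\{y\mid(r,y)\in\Phi\}$. Hence the final model
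satisfies
\begin{equation}\label{e:star}
\text{for all }y,z\in\Can\cap\VV_\alpha\text{ with }r_\alpha\langle y\rangle=z:
\qquad(y,z)\in A'\iff(r,y)\in\Phi .
\end{equation}
Some condition $p$ in the generic filter on $\PP^\alpha$ forces
\eqref{e:star} over $\VV_\alpha[\bH^\alpha]$. Its first coordinate
$q:=p(\alpha)$ consists of finitely many reals, so $q\in\VV_\alpha$. By
Lemma~\ref{l:read}, membership of $p$ in the generic filter is expressed
by $r\in C$ for a coded set $C$. Thus the following hold in
$\VV_\alpha[\bH^\alpha]$, where $\dot r$ denotes $r\rst\alpha$ followed by
the generic sequence of $\PP^\alpha$.
\begin{itemize}
\item[(i)] $q\in\QQ(h_\alpha)$, and for each $q'\le q$ in
  $\QQ(h_\alpha)$, some condition of $\PP^\alpha$ forces
  $\dot r_\alpha\in[q']$ and $\dot r\in C$.
\item[(ii)] $\PP^\alpha$ forces that $\dot r\in C$ implies
  \eqref{e:star}.
\end{itemize}
For (i), replace the first coordinate of $p$ by $q'$. Apart from
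$\bH^\alpha$, all parameters of these statements lie in $\VV_\alpha$. So
some $\rho\in\RR^\alpha$ forces (i) and (ii) over $\VV_\alpha$.

2. The objects $\rho$, $C$ and $\Phi$ belong to $V$, and this step takes
place there. Choose a countable set $b$ which contains $\alpha$, the
support of $\rho$, and supports for $C$, for $\Phi$ and for all plans
$\rho(\eta)$. Put
\[
a:=b\setminus\alpha,\qquad S:=\Omega^{b\cap\alpha}\times\Can\times\Can .
\]
We define a schedule $e$ on $a$ over $S$ by adding one variable pair to
$\rho$. For $v=(t,y,z)\in S$ let
\[
e_\alpha^v:=
\begin{cases}
\rho(\alpha)^t\cup\{(y,z)\}&\text{if }y\notin\dom\rho(\alpha)^t,\\
\rho(\alpha)^t&\text{otherwise.}
\end{cases}
\]
For $\eta\in a\setminus\{\alpha\}$ and $t'\in\Omega^{a\cap\eta}$, let
$e_\eta^{(v,t')}:=\rho(\eta)^{t\cup t'}$. Let $\Psi$ be the Borel set of
all $((t,y,z),t')\in S\times\Omega^a$ which satisfy
\[
\bigl(t\cup t'\in C\ \text{ and }\ t'_\alpha\langle y\rangle=z\bigr)
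\ \Longrightarrow\ (t\cup t',y)\in\Phi .
\]
Proposition~\ref{p:iter}, applied to $e$ and $\Psi$, yields a Borel set
$T\subseteq S$ and a padding $\bar e$.

3. In $\VV_\alpha$, put $t_0:=r\rst(b\cap\alpha)$ and $B:=T^{t_0}$. Let
$D$ consist of $\dom\rho(\alpha)^{t_0}$ together with the active and the
frozen points of $q$.

Fix $y,z\in\Can\cap\VV_\alpha$ with $y\notin D$, and put $v:=(t_0,y,z)$.
By Lemma~\ref{l:read}, $(y,z)=F(r\rst\alpha)$ for a coded map $F$ on
$\Omega^\alpha$. Substitute $F$ into $\bar e$: for $\eta\in a$, let
$\rho'(\eta)$ be the coded plan whose cut at $t\in\Omega^\eta$ is the cut
of $\bar e_\eta$ at
\[
\Bigl(\bigl(t\rst(b\cap\alpha),\,F(t\rst\alpha)\bigr),\ t\rst(a\cap\eta)\Bigr).
\]
With empty plans outside $a$, this defines a condition
$\rho'\in\RR^\alpha$, and $\rho'\le\rho$.

Pass to an extension of $\VV_\alpha$ by a generic filter on $\RR^\alpha$
which contains $\rho'$, and let $h_\alpha$ and $\PP^\alpha$ now be
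computed from this filter. This model is a generic extension of $V$. In
it, (i) and (ii) hold, $h_\alpha(y)=z$, and $\PP^\alpha$ follows $\bar e$
at $v$. By the choice of $T$,
\begin{equation}\label{e:B}
(y,z)\in B\iff\PP^\alpha\Vdash(v,\dot r\rst a)\in\Psi .
\end{equation}

4. If $(y,z)\in A'$, then (ii) shows that $\PP^\alpha$ forces the
implication which defines $\Psi$. So $(y,z)\in B$.

Now let $(y,z)\notin A'$. By Lemma~\ref{l:basic}(2), $y$ is active in some
$q'\le q$. By (i), some condition of $\PP^\alpha$ forces
$\dot r_\alpha\langle y\rangle=z$ and $\dot r\in C$. By (ii), this
condition forces $(\dot r,y)\notin\Phi$, hence
$(v,\dot r\rst a)\notin\Psi$. Thus $(y,z)\notin B$ by \eqref{e:B}.

Membership of $(y,z)$ in $A'$ and in $B$ does not depend on the auxiliary
extension, so the assertion follows.
\end{proof}

A closing-off argument turns this local statement into the principle we
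are after.

\begin{theorem}\label{t:S}
The principle {\rm(S)} holds in $V[\bH][\bG]$.
\end{theorem}

\begin{proof}
The principle is trivial for countable $Y$, and for countable $W$ it
follows by using constant maps. So we may assume $Y=W=\Can$. Let $A$ be a
counterexample. For each Borel code of a set $B\subseteq\Can\times\Can$
and each sequence of reals, with range $D$, choose a point of
$(A\triangle B)\setminus(D\times\Can)$.

Each $\VV_\beta$ has only $\aleph_1$ reals. Hence for a closed unbounded
set of $\alpha$, the points chosen for arguments in
$\bigcup_{\beta<\alpha}\VV_\beta$ lie in $\VV_\alpha$. By
Lemma~\ref{l:reflect} we find such an $\alpha$ of cofinality $\omega_1$
with $A\cap\VV_\alpha\in\VV_\alpha$. Take $B$ and $D$ from
Proposition~\ref{p:main}; we may assume $D\neq\emptyset$. A code for $B$
and an enumeration of $D$ lie in some $\VV_\beta$ with $\beta<\alpha$.
The point chosen for them lies in $\VV_\alpha$, which contradicts that
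proposition.
\end{proof}

Putting the pieces together, we obtain the main result.

\begin{theorem}\label{t:main}
If ZFC is consistent, then so is ZFC together with
$2^{\aleph_0}=\aleph_2$ and the statement that every disintegration into
$\sigma$-finite measures on Polish spaces is uniformly $\sigma$-finite.
Consequently, Maharam's problem is independent of ZFC.
\end{theorem}

\begin{proof}
Start from a model of CH, for instance $L$. There (M) fails, by
\cite{BJM} or by Proposition~\ref{p:neg}. In $V[\bH][\bG]$ it holds, by
Theorem~\ref{t:S} and Proposition~\ref{p:SM}. In particular CH fails in
the extension, which has at most $\aleph_2$ reals by Lemma~\ref{l:read}.
\end{proof}

It is worth seeing why a single function can reveal so much. The graph of
$f_\alpha$ meets each vertical line only once. But the condition $\rho$,
which already fixes the Borel description of $A[f_\alpha]$, constrains
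only countably many lines. Any point $(y,z)$ of $\VV_\alpha$ on another
line could still be put on the graph, so the description must contain the
right answer for each of them. T-measurability of the forcing relation
lets us read off all these answers with one Borel set.

\section{Conclusions \& Open Questions}\label{s:concl}

A family of $\sigma$-finite measures can be tested against a fixed Borel
set, against a set which varies with the index in a Borel way, or against
a set with an independent parameter. The first test is strictly weaker
than the second in ZFC (Example~\ref{e:zfc}). The third one, the
t-measurability of Doberkat and S\'anchez Terraf, is equivalent to having
a Borel density with respect to a finite kernel (Theorem~\ref{t:char}).
Maharam's problem concerns the step from the second to the third, and ZFC
does not decide it.

Our model was built for this purpose, and we do not know whether (S) or
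(M) follows from Martin's Axiom with $\neg$CH, or from the Proper Forcing
Axiom. We also do not know whether (M) implies (S), or whether either is
consistent with $2^{\aleph_0}>\aleph_2$; our reflection argument uses
that the intermediate models have only $\aleph_1$ reals.

Finally, the semantics of probabilistic programs works with s-finite
kernels, i.e., countable sums of finite kernels~\cite{VO}. By
Theorem~\ref{t:char}, a pointwise $\sigma$-finite kernel between Polish
spaces is s-finite iff it is t-measurable. We would like to know whether
this remains true when the individual measures are only s-finite. Our
proof relies on compact sets of finite positive measure, which such
measures need not have.

\end{document}
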